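\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\DeclareMathOperator*{\E}{\mathbb{E}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\env}{env}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\err}{err}
\newcommand{\Acc}{\mathrm{Acc}}
\newcommand{\on}{\{-1,1\}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\hc}[1]{\|#1\|_{\mathrm{hc}}}
\newcommand{\dt}{\mathrm{dt}}
\newcommand{\nof}{\mathrm{nof}}

\title{Approximating Cylinder Intersections by Juntas and Lifting Theorems for Three-Party Number-on-Forehead Communication}
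\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove query-to-communication lifting theorems for the three-party number-on-forehead model, with no restriction on the interaction. There is an explicit gadget of polynomial size such that, for every partial Boolean function $f$ on $n$ bits, the randomized, deterministic and nondeterministic complexities of the composed function are $\Theta(\log n)$ times the corresponding query complexities of $f$. In particular, quantum protocols in this model beat randomized ones exponentially for a partial function, and nearly cubically for total functions.

The proofs rest on a structure theorem for cylinder intersections. It shows that they are approximated by conical juntas with exponentially small error, as Kothari, Meka and Raghavendra showed for rectangles.
\end{abstract}

\section{Introduction}
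A lifting theorem turns a lower bound for decision trees into a lower bound for communication protocols. For two players such theorems are a standard tool. They rest on the fact that a large rectangle, seen through a suitable gadget, behaves like a non-negative combination of short conjunctions \cite{GLMWZ,KMR}.

Much less is known in the number-on-forehead (NOF) model \cite{CFL}, where rectangles are replaced by \emph{cylinder intersections}. To our knowledge, no lifting theorem with an explicit gadget of polynomial size was known for general NOF protocols, even with three players; see the survey \cite{dRGR} for background. Here we prove the junta approximation theorem for three-party cylinder intersections, together with lifting theorems that are tight up to constant factors.

\subsection{NOF protocols, decision trees, and the gadget}
The input to an NOF protocol is a triple $(x,y,z)$. Alice sees $(y,z)$, Bob sees $(x,z)$, and Charlie sees $(x,y)$. They write bits on a common board. The contents of the board determine who speaks next and, at the end, the output. The cost is the maximum number of bits written.

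\begin{definition}[The gadget]
Let $m=2^\ell$ and $\Sigma=\{0,1\}^{2m+1}$. For $s,s'\in\Sigma$ let
\[\mathrm{ip}(s,s')=(-1)^{s_0+\sum_{j=1}^{2m}s_js'_j}.\]
The gadget $g:\Sigma^m\times\Sigma^m\times[m]\to\on$ is $g(x,y,z)=\mathrm{ip}(x_z,y_z)$. For $n$ copies we put $X=Y=\Sigma^{n\times m}$ and $Z=[m]^n$, and define $G:X\times Y\times Z\to\on^n$ by
\[G(x,y,z)_i=\tau_{i,z_i}(x,y),\qquad\text{where }\ \tau_{i,k}(x,y)=\mathrm{ip}(x_{i,k},y_{i,k}).\]
\end{definition}

Thus Charlie knows an $n\times m$ \emph{table} $\tau$, and the other two players know a \emph{pointer} into each row. One coordinate of $G$ can be computed with $\ell+1$ bits: Alice writes $z_i$ and Charlie writes $\tau_{i,z_i}$.

A \emph{search problem} $F$ assigns to each $\zeta\in\on^n$ a set of valid outputs. Partial Boolean functions are a special case. We write $\mathsf D$ for deterministic complexity and $\mathsf R_\kappa$ for public-coin randomized complexity with error $\kappa$, with $\mathsf R=\mathsf R_{1/3}$. Superscripts distinguish decision trees from NOF protocols. For a partial Boolean function, $\mathsf N^\dt$ is the least $d$ such that the $1$-inputs can be covered by subcubes of codimension at most $d$ containing no $0$-input. Likewise, $\mathsf N^\nof$ is the logarithm of the least number of cylinder intersections (Definition~\ref{def:ci}) that cover the $1$-inputs and contain no $0$-input.

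\begin{theorem}[Lifting]\label{thm:lift}
There is an absolute constant $C$ such that the following hold whenever $n\ge2$ and $m=2^\ell\ge n^C$. For every search problem $F$ and every partial Boolean function $f$ on $\on^n$,
\begin{enumerate}
\item[(i)] $\mathsf R^\dt_{\kappa+m^{-1/50}}(F)\le 120\,\mathsf R^\nof_\kappa(F\circ G)/\ell$ for every $\kappa\ge0$;
\item[(ii)] $\mathsf D^\dt(F)\le 100\,\mathsf D^\nof(F\circ G)/\ell$;
\item[(iii)] $\mathsf N^\dt(f)\le 20\,\mathsf N^\nof(f\circ G)/\ell$.
\end{enumerate}
\end{theorem}

Simulating each query, or guessing and checking a certificate, gives matching upper bounds. After error reduction in (i), we therefore have for every partial Boolean function
\[\mathsf R^\nof(f\circ G)=\Theta(\ell\cdot\mathsf R^\dt(f)),\]
and the same for $\mathsf D$ and $\mathsf N$. With the smallest admissible $m$, the input length is $N=n^{O(1)}$ and $\ell=\Theta(\log n)$. Separations in query complexity now transfer to the NOF model. We record three of them, writing $\mathsf Q$ for bounded-error quantum complexity.

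\begin{corollary}\label{cor:quantum}
In the three-party NOF model:
\begin{enumerate}
\item[(a)] An explicit partial function on $N$ bits has $\mathsf Q^\nof=O(\log N)$ and $\mathsf R^\nof=N^{\Omega(1)}$.
\item[(b)] The total function $\mathrm{OR}_n\circ G$ has $\mathsf Q^\nof=O(\sqrt n\log n)$ and $\mathsf R^\nof=\Theta(n\log n)$.
\item[(c)] For every $c<3$ there are total functions with $\mathsf R^\nof=N^{\Omega(1)}$ and $\mathsf R^\nof\ge(\mathsf Q^\nof)^c$.
\end{enumerate}
\end{corollary}

\subsection{Approximating cylinder intersections by juntas}
\begin{definition}\label{def:ci}
A \emph{cylinder intersection} is a function $T(x,y,z)=u(x,y)\,v(x,z)\,w(y,z)$ with $u,v,w$ taking values in $\{0,1\}$. For any function $T$ on $X\times Y\times Z$ let
\[\Acc_T(\zeta)=\E[\,T(x,y,z)\mid G(x,y,z)=\zeta\,],\]
where $(x,y,z)$ is uniform.
\end{definition}

The inputs on which a protocol produces a given transcript form a cylinder intersection. We use the following terms from \cite{KMR}. A \emph{$d$-conjunction} is a function $2^{|I|}\one[\zeta_I=\rho]$ with $|I|\le d$. A function $h:\on^n\to\mathbb R$ is \emph{$\eps$-decaying} if it has mean zero and its Fourier coefficients satisfy $|\hat h(S)|\le\eps^{|S|}$.

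\begin{theorem}[Junta approximation]\label{thm:junta}
Let $n,m$ be as in Theorem~\ref{thm:lift} and let $\eps=m^{-1/20}$. For every cylinder intersection $T$ and every integer $0\le d\le n$,
\[\Acc_T=\sum_i c_i\,C_i\cdot(1+h_i)+\gamma,\]
where $c_i\ge0$, each $C_i$ is a $d$-conjunction, each $h_i$ is $\eps$-decaying, and $0\le\gamma\le\eps^{d+1}$ pointwise.
\end{theorem}

If $T$ has density at least $2^{-t}$, the error $\gamma$ is negligible already at degree $O(t/\ell)$. This is the three-party counterpart of the junta approximation theorem of \cite{KMR}.

\subsection{Previous work: discrepancy versus density increments}
For two players, lifting was proved for deterministic protocols in \cite{RM,GPW18}, for nondeterministic protocols in \cite{GLMWZ}, and for randomized protocols in \cite{GPW20}. Our round-by-round simulation follows the outline of \cite{GPW20}. For NOF protocols, Yang and Zhang \cite{YZ} and Wang \cite{Wang} proved lifting theorems under the restriction that communication is one-way.

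For general NOF protocols the main tool has been discrepancy \cite{BNS}, together with its generalization that lifts approximate degree \cite{CA,LS,She}. These methods also bound quantum communication \cite{LSS}. They therefore cannot give Theorem~\ref{thm:lift}(i), even for $f=\mathrm{OR}$. Counting arguments give some separations beyond discrepancy, but not explicit ones \cite{BDPW}.

The closest work in technique is that of Kelley, Lovett and Meka \cite{KLM}, sharpened by Kelley and Lyu \cite{KL}. They separated randomized from nondeterministic three-party communication for an explicit function, using the density increment method of Kelley and Meka \cite{KM}. Abboud, Fischer, Kelley, Lovett and Meka \cite{AFKLM} developed this method into a decomposition of a pair of dense graphs into regular pieces. Our Lemmas~\ref{lem:moments} and~\ref{lem:tail} are versions of the sifting and spectral positivity steps of these papers.

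For graphs of density $2^{-t}$, the decomposition of \cite{AFKLM} may shrink all three input sets by a factor $2^{\mathrm{poly}(t)}$. A tight lifting theorem can afford only $2^{O(t)}$ on the pointers, in total over all rounds. Our main technical contribution is a decomposition that achieves this (Theorem~\ref{thm:decomp}).

We also recall, but have not been able to verify, a recent announcement of an exponential quantum advantage for one particular three-party problem, based on \cite{KLM,AFKLM} and, we believe, due to H.~Wang, P.~Wu and G.~Yang. We claim no priority for Corollary~\ref{cor:quantum}(a) by itself.

Our results have two limitations. The proof handles three players and not more. The gadget has polynomial size, so we do not improve the known bounds for set disjointness.

\section{Proof overview}
Expectations without a subscript are over the uniform distribution. A \emph{density} is a non-negative function of mean $1$, and $\E_\pi[h]=\E[\pi h]$ for a density $\pi$. The letters $\pi,\sigma,\lambda$ always denote densities on $X,Y,Z$ respectively. We fix the parameters
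\[\eps=m^{-1/20},\qquad p=100\,n\ell,\qquad q=2^{28}p,\qquad \eta=\frac1{pq^2}.\]
We take $C$ so large that $m^{1/1000}$ exceeds $p$ and every absolute constant appearing below.

\subsection{Regular wedges}
Let $T=uvw$ be a cylinder intersection. H\"older's inequality removes Charlie's factor $u$ and bounds the bias of $G$ on $T$. However, this bound is relative to the size $T$ would have if the three factors were independent, and the true size can be far smaller. We therefore cut $vw$ into pieces on which no moderately dense $u$ can cause such a shortfall.

\begin{definition}[Wedges]
A \emph{wedge} with fixed set $I\subseteq[n]$ is a function $P=v(x,z)w(y,z)$ with $v,w\ge0$, such that $z_I$ is constant on the support of $P$. Its \emph{envelope} $\env(P)$ is the least $\xi\ge0$ for which there are densities $\pi,\sigma,\lambda$ with
\begin{equation}\label{eq:env}
P(x,y,z)\le\xi\cdot m^{|I|/8}\,\pi(x)^{1-\eta}\sigma(y)^{1-\eta}\lambda(z)^{3/4}\qquad\text{everywhere.}
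\end{equation}
Its \emph{weight} is $\wt(P)=\sqrt{\E[P]\env(P)}$. The set $I$ is part of the data.
\end{definition}

The exponents make it almost free to restrict $x$ or $y$, and costly to restrict $z$. The factor $m^{|I|/8}$ refunds half of that cost for pointers that are completely fixed.

For a non-negative function $a$ on $\supp\pi\times\supp\lambda$, define the \emph{hypercontractive norm}
\[\hc a=\max\Big\{\E_{\pi\times\lambda}\big[a(x,z)\,\phi(x)^{1-\eta}\psi(z)^{3/4}\big]\ :\ \phi,\psi\ge0,\ \E_\pi\phi=\E_\lambda\psi=1\Big\}.\]
For a function of $(y,z)$ we use $\sigma$ in place of $\pi$.

\begin{definition}[Regular wedges]
A \emph{regular wedge} with \emph{scale} $M>0$, \emph{level} $\Lambda$ and fixed set $I$ is a function
\[R(x,y,z)=M\,\pi(x)\sigma(y)\lambda(z)\,a(x,z)\,b(y,z),\]
where $a,b\ge0$ and the following hold on the supports of $\pi,\sigma,\lambda$.
\begin{enumerate}
\item[(R1)] Under $\lambda$, $z_I$ is constant, and $\Pr_\lambda[z_K=\beta]\le m^{-|K|/2}$ for all $K\subseteq[n]\setminus I$ and all $\beta$.
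\item[(R2)] $\E_\pi a(\cdot,z)=1$ and $\E_\lambda a(x,\cdot)=1$ for all $x,z$, and $\hc a\le1$.
\item[(R3)] $\E_\sigma b(\cdot,z)\le1$ for all $z$, and $\hc b\le64$. Each row mean $r(y)=\E_\lambda b(y,\cdot)$ is either $0$ or at least $1/64$.
\item[(R4)] With $\omega(z)=m^{|I|/8}\lambda(z)^{-1/4}$,
\[a\le\Lambda\,\pi^{-\eta}\omega,\qquad b\le\Lambda\,\sigma^{-\eta}\omega,\qquad ab\le\Lambda\,(\pi\sigma)^{-\eta}\omega .\]
\end{enumerate}
\end{definition}

On a regular wedge the unfixed coordinates of $G$ are nearly uniform, whatever Charlie's factor is. The simulation needs slightly more: this must remain true on average when the wedge is subdivided. Write $\chi_S(\zeta)=\prod_{i\in S}\zeta_i$.

\begin{theorem}[Pseudorandomness]\label{thm:pseudo}
Let $R$ be a regular wedge with scale $M$, fixed set $I$ and level at most $2^p$. Let $R_1,R_2,\dots$ be regular wedges of level at most $2^p$, with scales $M_j$, such that $\sum_jR_j\le R$ and $\sum_jM_j\le2^pM$. Then for every $u:X\times Y\to\{0,1\}$ and every non-empty $S\subseteq[n]\setminus I$,
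\[\sum_j\big|\E[uR_j\,\chi_S(G)]\big|\le\tfrac12\,\eps^{|S|}\big(\E[uR]+2^{-p/2}M\big).\]
\end{theorem}

The family may consist of $R$ alone. Note also that $S$ may meet the fixed sets of the $R_j$.

\subsection{Decomposing wedges}
\begin{theorem}[Decomposition]\label{thm:decomp}
Every wedge $P$ with fixed set $I$ is a finite or countable sum of regular wedges $R_j$, with fixed sets $I_j\supseteq I$, whose scales and levels satisfy
\[\sum_jM_j\sqrt{\Lambda_j}\le4\wt(P).\]
\end{theorem}

The loss is an absolute constant, so the theorem can be applied after every bit of a protocol. After $t$ bits the total of $M\sqrt\Lambda$ over all pieces is at most $8^t$. A piece with $d$ fixed pointers has $\sqrt\Lambda\ge m^{d/16}$, so almost all the mass lies in pieces with $O(t/\ell)$ fixed pointers. The decision tree queries exactly those coordinates.

To prove the theorem we repeatedly subtract from $v$ the best-fitting function of the shape \eqref{eq:env}. Optimality makes each subtracted piece satisfy (R1) and (R2) exactly. The other factor only has to satisfy the cruder condition (R3). Enforcing it discards wedges of at most half the original weight, and we recurse on those.

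\subsection{Organization}
The proofs are given top-down. After the preliminaries, Section~\ref{sec:lift} derives parts (i) and (ii) of Theorem~\ref{thm:lift} from Theorems~\ref{thm:pseudo} and~\ref{thm:decomp}. Section~\ref{sec:junta} derives Theorem~\ref{thm:junta} and part (iii). Sections~\ref{sec:pseudo} and~\ref{sec:decomp} prove the two theorems just stated, and Section~\ref{sec:quantum} proves Corollary~\ref{cor:quantum}.

\section{Preliminaries}
Logarithms are to base $2$. We often use that $\E_\pi[\pi^{-s}]\le1$ for every density $\pi$ and $0\le s\le1$.

\subsection{The gadget}
For a set of cells $K\subseteq[n]\times[m]$ let $\tau_K=\prod_{(i,k)\in K}\tau_{i,k}$.

\begin{fact}[Lindsey's lemma; see \cite{CG}]\label{fact:disc}
If $K\neq\emptyset$, then $|\E[\phi(x)\psi(y)\tau_K(x,y)]|\le2^{-m}\|\phi\|_\infty\|\psi\|_\infty$.
\end{fact}

Indeed, fix everything except the last $2m$ bits of the two strings in one cell of $K$. What remains of $\tau_K$ is a Hadamard matrix of order $2^{2m}$, which has operator norm $2^m$.

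Because of the bit $s_0$, the string $G(x,y,z)$ is exactly uniform. Hence $\Acc_T(\zeta)=2^n\E[T\,\one[G=\zeta]]$, which is at most $2^n\E[T]$ when $T\ge0$. Suppose that $G_I=\zeta_I$ on the support of $T$. Expanding the indicator in characters gives, for $J\supseteq I$,
\begin{equation}\label{eq:fourier}
2^{|J|}\,\E\big[T\,\one[G_J=\zeta_J]\big]=2^{|I|}\sum_{S\subseteq J\setminus I}\chi_S(\zeta)\,\E[T\chi_S(G)].
\end{equation}
For $J=[n]$ the left side is $\Acc_T(\zeta)$. The right side differs from $2^{|I|}\E[T]$ by at most $2^{|I|}\err_I(T)$, where
\[\err_I(T)=\sum_{\emptyset\ne S\subseteq[n]\setminus I}\big|\E[T\chi_S(G)]\big|.\]

\subsection{Basic properties of regular wedges}
Let $\Gamma=(2^{p+6})^{2/\eta+1}m^n$. Note that $\log\Gamma=O(p^4)$.

\begin{lemma}\label{lem:basic}
Every regular wedge satisfies $\E[R]\le M$, $\env(R)\le M\Lambda$, $\E_\lambda[\omega^4]\le1$, $\Lambda\ge1$, and
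\begin{equation}\label{eq:level}
2^{|I|}\le(\eps/16)^{|I|}\sqrt\Lambda .
\end{equation}
If $\Lambda\le2^p$, then $R\le\Gamma M$ everywhere, and $\pi(x)\sigma(y)\le\Gamma$ whenever $r(y)>0$.
\end{lemma}
\begin{proof}
The first bound follows from (R2) and (R3), and the second from (R4). By (R1),
\[\E_\lambda[\omega^4]=m^{|I|/2}\Pr[z\in\supp\lambda]\le m^{-|I|/2}.\]
Averaging the first inequality of (R4) over $\pi\times\lambda$ now gives $\Lambda\ge m^{|I|/8}$. This implies \eqref{eq:level}, since $\eps m^{1/16}=m^{1/80}\ge32$.

Averaging the first two inequalities of (R4) over $\lambda$ alone gives $\pi\le\Lambda^{1/\eta}$, and $\sigma(y)\le(64\Lambda)^{1/\eta}$ when $r(y)>0$. The last two claims follow from these bounds, the third inequality of (R4), and $\lambda\le m^n$.
\end{proof}

\section{From Protocols to Decision Trees}\label{sec:lift}
Fix a deterministic protocol $\Pi$, padded so that all transcripts have length $t$. We may assume $t\le n\ell$, since otherwise the decision tree may read its whole input.

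\subsection{States and moves}
A \emph{state} consists of a partial transcript, a function $u:X\times Y\to\{0,1\}$, a regular wedge $R$ with parameters $M,\Lambda,I$, and a string $\rho\in\on^I$. We require that every input in the support of $T=uR$ produces this partial transcript and has $G_I=\rho$. The initial state has $u=R=1$, $M=\Lambda=1$ and $I=\emptyset$.

Consider a state whose transcript is incomplete. For $c\in\{0,1\}$ let $e_c$ indicate that the next speaker writes $c$. It is a function of the two inputs that the speaker sees. Put $(u_c,P_c)=(ue_c,R)$ if the speaker is Charlie, and $(u_c,P_c)=(u,Re_c)$ otherwise. In both cases $T=u_0P_0+u_1P_1$, and $P_c\le R$ is a wedge with fixed set $I$ and weight at most $M\sqrt\Lambda$.

Decompose $P_0$ and $P_1$ by Theorem~\ref{thm:decomp}. A \emph{move} $k$ is a bit $c$ together with a piece $R_k$ of $P_c$. Let $M_k,\Lambda_k,I_k$ be the parameters of $R_k$, and put $T_k=u_cR_k$. Then
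\begin{equation}\label{eq:moves}
\sum_kT_k=T,\qquad \sum_kM_k\sqrt{\Lambda_k}\le8M\sqrt\Lambda .
\end{equation}

To \emph{make} the move $k$ on an input $\zeta$ with $\zeta_I=\rho$, we append $c$ to the transcript, query $\zeta$ on $I_k\setminus I$, and pass to the state with function
\[T'=T_k\cdot\one[G_{I_k}=\zeta_{I_k}].\]
The pointers in $I_k$ are constant on the support of $R_k$. So the new indicator can be written as a function of $(x,y)$ and absorbed into $u_c$. Note that $\Acc_{T'}(\zeta)=\Acc_{T_k}(\zeta)$.

Call a state \emph{safe} if $\Lambda\le2^{p/4}$ and $\E[T]\ge2^{-p/4}M$. Let $\delta=m^{-1/30}$.

\begin{lemma}\label{lem:step}
In a safe state, $\err_I(T)\le\delta\E[T]$. If its transcript is incomplete, then also
\[\sum_k\err_I(T_k)\le\delta\E[T].\]
\end{lemma}
\begin{proof}
We have $\sum_{S\ne\emptyset}\eps^{|S|}\le2n\eps$. The first claim is therefore Theorem~\ref{thm:pseudo} for the family $\{R\}$.

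For the second, fix $c$ and apply the theorem to $u_c$ and the pieces of $P_c$ of level at most $2^p$. Their scales sum to at most $2^pM$ by \eqref{eq:moves}. Over both values of $c$, these moves contribute at most $4n\eps\E[T]$.

By \eqref{eq:moves}, the scales of the moves with $\Lambda_k>2^p$ sum to at most $8\cdot2^{p/8-p/2}M\le8\cdot2^{-p/8}\E[T]$. Each of them has $\err_I(T_k)\le2^nM_k$. Finally, $4n\eps+2^{n+3-p/8}\le\delta$.
\end{proof}

\subsection{Randomized protocols}
Theorem~\ref{thm:lift}(i) follows by sampling the public coins and applying the next theorem to the resulting deterministic protocol.

\begin{theorem}
There is a randomized decision tree of depth at most $d=\lfloor120t/\ell\rfloor$ whose output on any $\zeta$ is within statistical distance $m^{-1/50}$ of the transcript of $\Pi$ on a uniform input from $G^{-1}(\zeta)$.
\end{theorem}
\begin{proof}
The tree starts in the initial state. It makes $t$ moves, choosing move $k$ with probability $\E[T_k]/\E[T]$, and outputs the transcript. It aborts if $\E[T]=0$, or if it is about to make a move with $|I_k|>d$. It therefore makes at most $d$ queries.

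Fix $\zeta$. The \emph{ideal walk} never aborts, and chooses move $k$ with probability $\Acc_{T_k}(\zeta)/\Acc_T(\zeta)$. It reaches a state with probability $\Acc_T(\zeta)$. On $G^{-1}(\zeta)$, the functions $T$ of the states available after $s$ moves sum to $1$, and each is supported on inputs producing its transcript. So the final transcript of the ideal walk has exactly the desired distribution.

By \eqref{eq:moves}, the states available on input $\zeta$ after $s\le t$ moves satisfy $\sum M\sqrt\Lambda\le8^t$. An unsafe state has $\E[T]\le2^{-p/8}M\sqrt\Lambda$. Hence the ideal walk is in an unsafe state after $s$ moves with probability at most
\[2^{n-p/8}\,8^t\le m^{-n}.\]
A safe state has $\Acc_T(\zeta)\le2^{|I|+1}M$, by \eqref{eq:fourier} and Lemma~\ref{lem:step}. By \eqref{eq:level}, the ideal walk is in a safe state with $|I|>d$ after $s$ moves with probability at most
\[2(\eps/16)^{d+1}\,8^t\le m^{-(d+1)/20}\,m^{(d+1)/40}\le m^{-1/40}.\]

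In a safe state, \eqref{eq:fourier} and Lemma~\ref{lem:step} also give
\[\sum_k\big|2^{-|I|}\Acc_{T_k}(\zeta)-\E[T_k]\big|\le\delta\E[T].\]
So the two distributions of the next move are within statistical distance $\delta$. Coupling the walks move by move, the outputs differ with probability at most $t(\delta+m^{-n}+m^{-1/40})\le m^{-1/50}$.
\end{proof}

\subsection{Deterministic protocols}
\begin{proof}[Proof of Theorem~\ref{thm:lift}(ii)]
Let $\Pi$ solve $F\circ G$. For a state with $\E[T]>0$ let
\[\Psi=\frac{M\sqrt\Lambda}{2^{|I|}\E[T]}.\]
We choose moves so that $\Psi\le32^s$ after $s$ moves. This holds initially.

Suppose $\Psi\le32^t$. Since $\E[T]\le M$ and $\Lambda\ge1$, both $\sqrt\Lambda$ and $M/\E[T]$ are at most $2^{|I|}\Psi\le2^{p/8}$. So the state is safe. Moreover, \eqref{eq:level} gives $\eps^{-|I|}\le\Psi$, and hence $|I|\le100t/\ell$.

By Lemma~\ref{lem:step}, the moves with $\err_I(T_k)\le\E[T_k]/2$ carry more than half of $\E[T]$. By \eqref{eq:moves}, one of them has $\E[T_k]>0$ and
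\[M_k\sqrt{\Lambda_k}/\E[T_k]\le16\,M\sqrt\Lambda/\E[T].\]
The tree makes this move. Whatever the answers to the queries, \eqref{eq:fourier} gives $2^{|I_k|}\E[T']\ge2^{|I|}\E[T_k]/2$. So $\Psi$ grows by a factor of at most $32$.

The final state is safe, so $\Acc_T(\zeta)>0$ by \eqref{eq:fourier} and Lemma~\ref{lem:step}. Its transcript is thus produced by some input in $G^{-1}(\zeta)$, and the corresponding output is valid for $\zeta$.
\end{proof}

\section{The Junta Approximation Theorem}\label{sec:junta}
\begin{proof}[Proof of Theorem~\ref{thm:junta}]
Let $T=uvw$. The wedge $vw$, with empty fixed set, has weight at most $1$. By Theorem~\ref{thm:decomp}, $vw=\sum_jR_j$ with $\sum_jM_j\sqrt{\Lambda_j}\le4$. For $\rho\in\on^{I_j}$ put
\[T_{j,\rho}=uR_j\,\one[G_{I_j}=\rho].\]
These functions sum to $T$. As before, each is $R_j$ times a $\{0,1\}$-valued function of $(x,y)$. Call $(j,\rho)$ \emph{good} if $\Lambda_j\le2^p$ and $\E[T_{j,\rho}]\ge2^{-p/2}M_j$. For a good pair, Theorem~\ref{thm:pseudo} and \eqref{eq:fourier} give
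\[\Acc_{T_{j,\rho}}(\zeta)=\E[T_{j,\rho}]\cdot2^{|I_j|}\one[\zeta_{I_j}=\rho]\cdot(1+h_{j,\rho}(\zeta)),\]
where $h_{j,\rho}$ is $\eps$-decaying. In particular $|h_{j,\rho}|\le2n\eps<1$.

The good pairs with $|I_j|\le d$ form the main term. Terms with the same conjunction can be merged, because $\eps$-decaying functions form a closed convex set. Let $\gamma\ge0$ be the contribution of all other pairs.

At a given $\zeta$, only one $\rho$ contributes for each $j$. By \eqref{eq:level}, the good pairs with $|I_j|>d$ contribute at most
\[\sum_{j:\,|I_j|>d}2^{|I_j|+1}M_j\le8(\eps/16)^{d+1}\le\eps^{d+1}/2.\]
For each $j$, the pairs that are not good have total mean at most $2^{n-p/2}M_j\sqrt{\Lambda_j}$. Together they contribute at most $2^{2n+2-p/2}\le\eps^{n+1}/2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lift}(iii)]
Take a cover for $f\circ G$ by $2^t$ cylinder intersections, and let $d=\lfloor20t/\ell\rfloor$. We may assume $d\le n$. If $f(\zeta)=1$, some $T$ in the cover has $\Acc_T(\zeta)\ge2^{-t}>\eps^{d+1}$. By Theorem~\ref{thm:junta}, some term with $c_i>0$ has $C_i(\zeta)>0$. Since $|h_i|<1$, the function $\Acc_T$ is positive on the whole subcube $\supp C_i$. This subcube therefore contains no $0$-input of $f$.
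\end{proof}

\section{Pseudorandomness of Regular Wedges}\label{sec:pseudo}
Throughout this section $R$ is a regular wedge of level $\Lambda\le2^p$. Norms of functions of $z^1,\dots,z^j$ are taken with these variables drawn independently from $\lambda$. Define
\[V^a_j(z^1,\dots,z^j)=\E_{x\sim\pi}\prod_{i=1}^ja(x,z^i),\qquad V^b_j(z^1,\dots,z^j)=\E_{y\sim\sigma}\prod_{i=1}^jb(y,z^i).\]

\subsection{Moments and the lower tail}
\begin{lemma}\label{lem:moments}
For $j\le q$ we have $\|V^a_j\|_4\le2$ and $\|V^b_j\|_4\le2\cdot64^j$.
\end{lemma}
\begin{proof}
We treat both cases at once. Suppose $\hc a\le L$ with $L\ge1$, and $a\le\Lambda\pi^{-\eta}\omega$. We show by induction that $\|V^a_j\|_4\le L^j\Lambda^{\eta j^2}$. This suffices, as $\Lambda^{\eta q^2}\le2$. The case $j=0$ is trivial.

Fix $z^1,\dots,z^j$ and let $h(x)=\prod_{i\le j}a(x,z^i)$. By the duality of $L^4$ and $L^{4/3}$, and then by log-convexity of norms,
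\[\|V^a_{j+1}(z^1,\dots,z^j,\cdot)\|_{L^4(\lambda)}\le L\,\|h\|_{L^{1/(1-\eta)}(\pi)}\le L\,\|h\|_{L^1(\pi)}^{1-2\eta}\,\|h\|_{L^2(\pi)}^{2\eta}.\]
Here $\|h\|_{L^1(\pi)}=V^a_j$. Since $4j\eta\le1$,
\[\E_{z^1,\dots,z^j}\|h\|_{L^2(\pi)}^4\le\E_{z^1,\dots,z^j}\E_\pi[h^4]\le\Lambda^{4j}\,\E_\pi[\pi^{-4j\eta}]\,\big(\E_\lambda\omega^4\big)^j\le\Lambda^{4j}.\]
H\"older's inequality now gives $\|V^a_{j+1}\|_4\le L\,\|V^a_j\|_4^{1-2\eta}\Lambda^{2\eta j}\le L^{j+1}\Lambda^{\eta(j+1)^2}$.
\end{proof}

\begin{lemma}\label{lem:tail}
Let $\alpha(x,y)=\E_{z\sim\lambda}[a(x,z)b(y,z)]$. Then
\[\Pr_{\pi\times\sigma}\big[\,r(y)>0\text{ and }\alpha(x,y)<1/128\,\big]\le4\cdot2^{-p}.\]
\end{lemma}
\begin{proof}
Let $U_j(z^1,\dots,z^j)=\E_{x\sim\pi}\prod_{i\le j}(a(x,z^i)-1)$. Then
\[V^a_q=\sum_{J\subseteq[q]}U_{|J|}\big((z^i)_{i\in J}\big).\]
By (R2), $U_j$ has mean zero in each of its variables, so the summands are orthogonal. Hence $\binom qp\|U_p\|_2^2\le\|V^a_q\|_2^2\le4$. As $\binom qp\ge(q/p)^p=2^{28p}$, we get $\|U_p\|_2\le2\cdot2^{-14p}$.

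Now $\alpha(x,y)-r(y)=\E_\lambda[(a-1)b]$. Expanding the $p$-th power,
\[\E_{\pi\times\sigma}\big[(\alpha-r)^p\big]=\E_{z^1,\dots,z^p}[U_pV^b_p]\le\|U_p\|_2\,\|V^b_p\|_2\le4\cdot2^{-8p}.\]
By (R3), the event in the lemma implies $|\alpha-r|\ge2^{-7}$. Since $p$ is even, Markov's inequality finishes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:pseudo}}
\paragraph{Truncation.}
Let $A=\{x:\pi(x)\ge2^{-p}\}$ and $B=\{y:\sigma(y)\ge2^{-p},\ r(y)>0\}$. A density gives probability at most $2^{-p}$ to the set where it is below $2^{-p}$. So the inputs with $x\notin A$ contribute at most $2^{-p}M$ to $\E[R]$, by (R2) and (R3). Since $\hc b\le64$, those with $y\notin B$ contribute at most $64\cdot2^{-p(1-\eta)}M\le128\cdot2^{-p}M$.

Let $s_j\in\on$ be the sign of $\E[uR_j\chi_S(G)]$. On $A\times B\times\supp\lambda$ define
\[H=\frac{\sum_js_jR_j}{M\pi\sigma\lambda},\]
and put $H=0$ elsewhere. Then $|H|\le ab$. Let
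\[\Phi(x,y)=\E_{z\sim\lambda}[H\chi_S(G)],\qquad \nu=\E_{\pi\times\sigma}[u\,\one_{A\times B}].\]
By H\"older's inequality, with the norm taken under $\pi\times\sigma$,
\begin{equation}\label{eq:holder}
\sum_j\big|\E[uR_j\chi_S(G)]\big|\le M\nu^{1-1/p}\,\|\Phi\|_p+129\cdot2^{-p}M.
\end{equation}

\paragraph{Charlie's factor.}
By Lemma~\ref{lem:tail}, $\E[uR]=M\E_{\pi\times\sigma}[u\alpha]\ge M(\nu-4\cdot2^{-p})/128$. Also $\nu^{1-1/p}\le2\nu+2\cdot2^{-p}$, as one sees by comparing $\nu$ with $2^{-p}$. Therefore
\begin{equation}\label{eq:nu}
M\nu^{1-1/p}\le256\,\E[uR]+10\cdot2^{-p}M.
\end{equation}

\paragraph{The $p$-th moment.}
For $\vec z=(z^1,\dots,z^p)$, let $K(\vec z)$ be the set of cells $(i,k)$ such that $i\in S$ and $k$ occurs an odd number of times among $z^1_i,\dots,z^p_i$. Then
\begin{equation}\label{eq:moment}
\|\Phi\|_p^p=\E_{\vec z\sim\lambda^p}\ \E_{x,y}\Big[\pi(x)\sigma(y)\prod_{e=1}^pH(x,y,z^e)\cdot\tau_{K(\vec z)}(x,y)\Big],
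\end{equation}
where $x,y$ are uniform.

First let $K(\vec z)\ne\emptyset$. Expand $\pi\sigma\prod_eH(x,y,z^e)$ as a sum over indices $j_1,\dots,j_p$. Each $R_j$ is a wedge, so each term has the form $\phi(x)\psi(y)$. By Lemma~\ref{lem:basic} and the definition of $A$ and $B$, its absolute value is at most
\[\Gamma\prod_{e=1}^p\frac{2^{2p}\,\Gamma M_{j_e}}{M\lambda(z^e)}.\]
Apply Fact~\ref{fact:disc} to each term, and use $\sum_jM_j\le2^pM$ and $\E_\lambda[1/\lambda]\le1$. These tuples contribute to \eqref{eq:moment} at most
\[2^{-m}\,\Gamma\,(2^{3p}\Gamma)^p=2^{-m+O(p^5)}\le m^{-np}.\]

Next let $K(\vec z)=\emptyset$. Then for each $i\in S$ there is a perfect matching of $[p]$ such that matched samples agree in coordinate $i$. There are at most $p^{p|S|/2}$ choices of these matchings. Fix one choice, and let $S_e$ be the set of $i\in S$ whose matching pairs $e$ with a smaller index. Then $\sum_e|S_e|=p|S|/2$. Given the earlier samples, $z^e$ has the required values on $S_e$ with probability at most $m^{-|S_e|/2}$, by (R1). Hence
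\[\Pr[K(\vec z)=\emptyset]\le(p^2/m)^{p|S|/4}\le m^{-p|S|/8}.\]
Since $|H|\le ab$, the inner expectation in \eqref{eq:moment} is at most $V^a_pV^b_p$. By H\"older's inequality and Lemma~\ref{lem:moments}, these tuples contribute at most
\[\Pr[K(\vec z)=\emptyset]^{1/2}\,\|V^a_p\|_4\,\|V^b_p\|_4\le4\cdot64^p\,m^{-p|S|/16}.\]

The two cases give $\|\Phi\|_p\le128\,m^{-|S|/16}$. With \eqref{eq:nu}, the right side of \eqref{eq:holder} is at most
\[2^{15}m^{-|S|/16}\,\E[uR]+1409\cdot2^{-p}M.\]
This is at most $\frac12\eps^{|S|}(\E[uR]+2^{-p/2}M)$, because $m^{1/80}\ge2^{16}$ and $2^{-p/2}=m^{-50n}$.\qed

\section{Decomposition of Wedges}\label{sec:decomp}
We regularize the two factors one after the other, and then recurse on what is left over.

\subsection{The first factor}
\begin{lemma}\label{lem:first}
Every wedge $P$ with fixed set $I$ is a finite sum of wedges $Q=M\pi\sigma\lambda\,ab$, each with its own densities, level $\Lambda$ and fixed set $J\supseteq I$, such that:
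\begin{enumerate}
\item each $Q$ satisfies (R1), (R2) and (R4), and $\E_\sigma b(\cdot,z)=1$ for $z\in\supp\lambda$;
\item the sum of $M\sqrt\Lambda$ over all $Q$ is at most $2\wt(P)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Assume $P\ne0$. Let $\xi=\env(P)$, witnessed by $\pi_0,\sigma,\lambda_0$. We may assume that $z_I$ is constant on $\supp\lambda_0$, since conditioning $\lambda_0$ on the value that $z_I$ takes on $\supp P$ preserves \eqref{eq:env}.

Write $P=vw$. If $P(\cdot,\cdot,z)=0$, set both factors to zero at $z$. For every other $z$, move a scalar between the factors so that the maximum of $w(y,z)/\sigma(y)^{1-\eta}$ over $\supp\sigma$ is $1$. Then
\begin{equation}\label{eq:normal}
w\le\sigma^{1-\eta},\qquad v\le\xi\,m^{|I|/8}\pi_0^{1-\eta}\lambda_0^{3/4}.
\end{equation}
A \emph{candidate} is a triple $(J,\pi,\lambda)$ with $J\supseteq I$ and $z_J$ constant on $\supp\lambda$. Candidates form a compact set. We repeat the following steps while $v\ne0$.
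\begin{enumerate}
\item To each candidate associate the function $v'=\one[v>0]\cdot m^{|J|/8}\pi^{1-\eta}\lambda^{3/4}$ and the \emph{score} $\E[v'w]$. Choose a candidate of maximum score, and call this score $1/\Lambda$.
\item Let $\xi'$ be the largest number with $\xi'v'\le v$. Output $Q=\xi'v'w$, and put $M=\E[Q]=\xi'/\Lambda$.
\item Replace $v$ by $v-\xi'v'$.
\end{enumerate}

\emph{Total weight.} Let $\mu_i>0$ be the value of $\E[vw]$ at the start of round $i$. By \eqref{eq:normal}, the candidate $(I,\pi_0,\lambda_0)$ has score at least $\mu_i/\xi$. So the round is well defined and $\Lambda\le\xi/\mu_i$. Each round shrinks the support of $v$, so the procedure stops. In round $i$ we have $M=\mu_i-\mu_{i+1}$, and thus
\[M\sqrt\Lambda\le\sqrt\xi\cdot\frac{\mu_i-\mu_{i+1}}{\sqrt{\mu_i}}\le2\sqrt\xi\,\big(\sqrt{\mu_i}-\sqrt{\mu_{i+1}}\big).\]
Summing over $i$ gives the second claim.

\emph{Regularity.} Fix an output $Q$ and its candidate $(J,\pi,\lambda)$. Let $\phi,\psi\ge0$ satisfy $\E_\pi\phi=\E_\lambda\psi=1$. Comparing with the candidate $(J,\pi\phi,\lambda\psi)$ gives
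\begin{equation}\label{eq:opt}
\E\big[Q\,\phi(x)^{1-\eta}\psi(z)^{3/4}\big]\le M,
\end{equation}
with equality at $\phi=\psi=1$. The first-order condition in $\phi$ at this interior maximum says that the $x$-marginal of the density $Q/M$ is proportional to $\pi$ on $\supp\pi$. The marginal vanishes elsewhere, so it equals $\pi$. In the same way the $z$-marginal is $\lambda$.

Define $a$ and $b$ so that the $(x,z)$-marginal of $Q/M$ is $\pi\lambda a$ and the $(y,z)$-marginal is $\sigma\lambda b$. Under $Q/M$ the variables $x$ and $y$ are independent given $z$, so $Q=M\pi\sigma\lambda\,ab$. The conditions on the means of $a$ and $b$ follow from the marginals just found, and \eqref{eq:opt} says that $\hc a\le1$. This proves (R2).

For (R1), let $K\subseteq[n]\setminus J$ and suppose that $\theta=\Pr_\lambda[z_K=\beta]$ is positive. Replace $J$ by $J\cup K$ and condition $\lambda$ on $z_K=\beta$. Since the $z$-marginal of $Q/M$ is $\lambda$, this multiplies the score by $m^{|K|/8}\theta^{1/4}$. By maximality, $\theta\le m^{-|K|/2}$.

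Finally, \eqref{eq:normal} and $\xi'=M\Lambda$ give $Q\le M\Lambda\,m^{|J|/8}(\pi\sigma)^{1-\eta}\lambda^{3/4}$. This is the third inequality of (R4). Averaging it over $y\sim\sigma$ gives the first, and averaging it over $x\sim\pi$ gives the second.
\end{proof}

\subsection{The second factor}
\begin{lemma}\label{lem:second}
Each $Q$ from Lemma~\ref{lem:first} is the sum of a regular wedge with the same $M,\Lambda,J$ and finitely many wedges with fixed set $J$ and total weight at most $M\sqrt\Lambda/4$.
\end{lemma}
\begin{proof}
We only decrease $b$, which preserves (R1), (R2), (R4) and $\E_\sigma b(\cdot,z)\le1$. Subtracting $b'$ from $b$ splits off the wedge $Q'=M\pi\sigma\lambda\,ab'$. By (R2), its mean is $M\E_{\sigma\times\lambda}[b']$.

While $\hc b>64$, choose $\phi,\psi$ attaining this norm. Let $s$ be the largest number such that $s\phi^{1-\eta}\psi^{3/4}\le1$ on $\supp b$, and subtract $b'=s\,b\,\phi^{1-\eta}\psi^{3/4}$. The support of $b$ shrinks, so this loop stops. The wedge split off has $\E[Q']>64sM$. By (R4), the densities $\pi,\sigma\phi,\lambda\psi$ witness $\env(Q')\le sM\Lambda$. Hence
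\[\wt(Q')\le\E[Q']\sqrt\Lambda/8 .\]
The means of these wedges sum to at most $M$, so their total weight is at most $M\sqrt\Lambda/8$.

Now subtract, in one step, all rows of $b$ with $\E_\lambda b(y,\cdot)<1/64$. The wedge split off has mean at most $M/64$ and envelope at most $M\Lambda$. So its weight is at most $M\sqrt\Lambda/8$. What remains satisfies (R3).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:decomp}]
The two lemmas write $P$ as a sum of regular wedges with $\sum M\sqrt\Lambda\le2\wt(P)$ and leftover wedges of total weight at most $\wt(P)/2$. All fixed sets contain $I$. Apply the same step to every leftover wedge, and continue. The regular wedges obtained satisfy
\[\sum_jM_j\sqrt{\Lambda_j}\le2\wt(P)\,(1+\tfrac12+\tfrac14+\cdots)=4\wt(P).\]

It remains to check that they sum to $P$. A wedge $P'$ with fixed set $J$ is supported on a fraction $m^{-|J|}$ of $Z$. So \eqref{eq:env} and H\"older's inequality give $\E[P']\le\env(P')\,m^{|J|/8-|J|/4}$, and therefore $\E[P']\le\wt(P')$. After $i$ rounds the leftover thus has mean at most $2^{-i}\wt(P)$. The domain is finite, so the leftover tends to zero pointwise.
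\end{proof}

\section{Quantum versus Randomized NOF Communication}\label{sec:quantum}
In a quantum NOF protocol the players have the same views as before and exchange qubits.

\begin{proof}[Proof of Corollary~\ref{cor:quantum}]
Let $m$ be the least power of two that is at least $n^C$. Then $G$ is computable in polynomial time and has $N=n^{O(1)}$ input bits.

The players can run a quantum query algorithm for $f$ as in \cite{BCW}. Alice holds its state. For each query she appends $z_i$ to the index $i$ and sends the query registers to Charlie. He applies the query using $\tau_{i,z_i}$ and returns them, and Alice uncomputes $z_i$. Together with Theorem~\ref{thm:lift}, this gives
\[\mathsf Q^\nof(f\circ G)=O(\mathsf Q^\dt(f)\log n),\qquad \mathsf R^\nof(f\circ G)=\Theta(\mathsf R^\dt(f)\log n).\]

For (a), Forrelation is an explicit partial function with $\mathsf Q^\dt=O(1)$ and $\mathsf R^\dt=\Omega(\sqrt n/\log n)$ \cite{AA}. For (b), $\mathrm{OR}_n$ has $\mathsf Q^\dt=O(\sqrt n)$ \cite{Gro} and $\mathsf R^\dt=\Theta(n)$. For (c), fix $c<c'<3$. There are total functions with $\mathsf R^\dt=n^{\Omega(1)}$ and $\mathsf R^\dt\ge(\mathsf Q^\dt)^{c'}$ \cite{BS,SSW}. For large $n$, the gap between $c$ and $c'$ absorbs the logarithmic factors.
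\end{proof}

\end{document}
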